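\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Yau's Pinching Problem in Dimension Six]{Geodesics, the Gauss--Bonnet Integrand, and Yau's Pinching Problem in Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed, simply connected Riemannian six-manifold $M$ is diffeomorphic to the sphere if
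\[
K_{\min}>\tfrac58\,S_0,
\]
where $K_{\min}$ is the minimum of the sectional curvature over $M$ and $S_0$ is the normalized scalar curvature. The constant is optimal. When equality is allowed, the only further example is $\CP^3$ with the Fubini--Study metric. This solves Yau's pinching problem of 1990, in its global form, in dimension six.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Berger \cite{Ber60} and Klingenberg \cite{Kli61}, a closed, simply connected Riemannian manifold with $K_{\min}>\frac14K_{\max}$ is homeomorphic to a sphere. Micallef and Moore \cite{MM88} reached the same conclusion from positive isotropic curvature, and Brendle and Schoen \cite{BS09} obtained a diffeomorphism from quarter-pinching by means of the Ricci flow. In 1990, Yau \cite[Problem 12]{Yau93} asked whether such a theorem survives when $K_{\max}$ is traded for the normalized scalar curvature $S_0=\frac{S}{n(n-1)}$. Complex projective space has $K_{\min}=\frac{n-1}{n+2}S_0$, so the question takes the following form (see \cite{GX12,Li25}).

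\begin{problem}[Yau]\label{prob}
Let $(M^n,g)$, $n\geq4$, be closed and simply connected, and suppose that
\[
K_{\min}>\frac{n-1}{n+2}\,S_0
\]
everywhere. Must $M$ be homeomorphic to $\Sph^n$?
\end{problem}

In this article $K_{\min}$ is the minimum over all of $M$, as in the classical theorem from which Yau's question starts. There is also a pointwise form of the problem, in which the minimum is taken in each tangent space separately. It asks for more, although the two forms agree when the scalar curvature is constant.

Our main result is an affirmative answer in dimension six.

\begin{theorem}\label{thm main}
Let $(M^6,g)$ be a closed, simply connected Riemannian manifold with $K_{\min}>\frac58S_0$ everywhere. Then $M$ is diffeomorphic to $\Sph^6$.
\end{theorem}

After scaling so that $K_{\min}=1$, the hypothesis reads $S<48$. The value $48$ is attained by $\CP^3$ and cannot be raised.

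Problem \ref{prob} was solved for $n=4$ by Costa and Ribeiro \cite{CR14}, and for Einstein metrics by Xu and Gu \cite{XG14}. We know of no solution in the literature in any dimension above four. Gu and Xu \cite{GX12} proved a sphere theorem with the constant $\frac{n(n-1)}{n^2-n+6}$. Li \cite{Li25} lowered this to $\frac{n(n-1)}{n^2-n+12}$ by passing to positive isotropic curvature, and Ge \cite{Ge26} obtained a diffeomorphism under Li's hypothesis. For $n=6$ and $K_{\min}=1$, these results cover $S<36$ and $S<42$, respectively. Ge also showed that beyond Li's constant the curvature tensor need not have nonnegative isotropic curvature, so this route ends at $42$.

With Yau's constant itself, Ge \cite{Ge26} proved that $b_2(M)=0$, and Li, Matinpour, and Petersen \cite{LMP26} proved that $M$ is a rational homology sphere. Both results hold in all dimensions and under pointwise pinching. They use harmonic forms, which do not detect torsion, and torsion is the obstacle that remains. We remove it with the following estimate for the loop space $\Omega M$, which holds in every characteristic.

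\begin{theorem}\label{thm loop}
Let $(M^6,g)$ be a closed, simply connected Riemannian manifold with $K_{\min}\geq1$ and $S\leq48$. Let $\F$ be a field, and put $\beta_j=\dim H_j(\Omega M;\F)$. Then
\[
\chi(M)\,(9\beta_3+16\beta_4)<260.
\]
\end{theorem}

For a rational homology sphere with torsion, and a suitable finite field, the left-hand side is at least $264$. This gives Theorem \ref{thm main}.

The proof of Theorem \ref{thm loop} compares two bounds for the volume. The Betti numbers $\beta_j$ force geodesics of index $j$ to exist between almost every pair of points, and counting these geodesics bounds the volume from above. The Gauss--Bonnet formula bounds it from below. The first bound is weakest when the Ricci curvature is concentrated in two directions, and that is exactly when the second is strongest. The proof depends on keeping track of this compensation.

The idea of bounding the Betti numbers of the loop space by integrating the Jacobian of the exponential map is due to Berger and Bott \cite{BB62}. To control that Jacobian past conjugate points using only the Ricci curvature, we use two tools from spectral theory: the Birman--Schwinger principle \cite{Sch61} and the determinant formula of Gelfand and Yaglom \cite{GY60}.

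We also determine what happens when equality is allowed.

\begin{theorem}\label{thm rigidity}
Let $(M^6,g)$ be a closed, connected, nonflat Riemannian manifold with $K_{\min}\geq\frac58S_0$ everywhere. Then one of the following holds:
\begin{enumerate}
\item the universal cover of $M$ is diffeomorphic to $\Sph^6$;
\item the universal cover of $(M,g)$ is isometric, up to scaling, to $\CP^3$ with the Fubini--Study metric.
\end{enumerate}
\end{theorem}

These results fall short of a full solution of Yau's problem. We do not treat $n=5$ or $n\geq7$, nor the pointwise form when the scalar curvature is not constant. The volume bound needs $\chi(M)>0$. Our estimate of the Gauss--Bonnet integrand needs its nonnegativity in codimension two, which follows from nonnegative sectional curvature on four-dimensional spaces but not on six-dimensional ones \cite{Ger76}.

Section 2 contains the algebraic estimates. In Section 3 we count geodesics and prove Theorem \ref{thm loop}. Section 4 examines the loop space in the presence of torsion and deduces Theorem \ref{thm main}. Theorem \ref{thm rigidity} is proved in Section 5.

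\section{Curvature Conditions}

Throughout this section, $V$ is a Euclidean vector space of dimension six.

\subsection{Preliminaries}
For an algebraic curvature tensor $A$ and an orthonormal basis $\{e_i\}$, the sectional curvature of the plane spanned by $e_1,e_2$ is $A_{1212}$. We write
\[
\Ric(A)_{ij}=\sum_kA_{ikjk},\qquad S(A)=\tr\Ric(A),\qquad
\langle A,B\rangle=\frac14\sum_{i,j,k,l}A_{ijkl}B_{ijkl}.
\]
Symmetric two-tensors carry the inner product $\sum a_{ij}b_{ij}$. The tensor of constant curvature one is denoted by $I$, so that $\langle I,A\rangle=\frac12S(A)$. The symbol $\EE$ denotes expectation with respect to a standard Gaussian vector $v\in V$.

For algebraic curvature tensors $A^1,\dots,A^k$ on a Euclidean space of dimension $2k$, define
\[
\Pf(A^1,\dots,A^k)=\frac1{2^k(2k)!}\sum_{\sigma,\tau}\sgn\sigma\,\sgn\tau\prod_{l=1}^kA^l_{\sigma(2l-1)\sigma(2l)\tau(2l-1)\tau(2l)},
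\]
where $\sigma$ and $\tau$ run over the permutations of $\{1,\dots,2k\}$. This form is symmetric, multilinear, and independent of the orthonormal basis. We abbreviate $\Pf(A)=\Pf(A,\dots,A)$, and note that $\Pf(I)=1$.

Two classical facts will be used. The first is the Gauss--Bonnet formula \cite{Che44}. On a closed six-manifold with curvature tensor $R$ it reads
\begin{equation}\label{GB}
\int_M\Pf(R)=\frac{\chi(M)}2\,|\Sph^6|=\frac{8}{15}\,\chi(M)\,|\Sph^5|.
\end{equation}
The second is Milnor's inequality, published in \cite{Che55}: in dimension four, $\Pf(A)\geq0$ whenever $A$ has nonnegative sectional curvature.

If $R$ has sectional curvature at least $1$ and scalar curvature at most $48$, then $E=R-I$ satisfies
\begin{equation}\label{cond}
E\text{ has nonnegative sectional curvature, and } s:=\tfrac12S(E)\leq9.
\end{equation}
For such a tensor $E$, we set
\begin{equation}\label{defs}
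\rho=\Ric(E),\qquad\theta=\frac{|\rho|^2}{162},\qquad
\mu=\frac1{|\Sph^5|}\int_{|u|=1}\rho(u,u)^5\,du.
\end{equation}
In any orthonormal basis, $0\leq\rho_{11}=\sum_jE_{1j1j}\leq\sum_{i<j}E_{ijij}=s$. So the eigenvalues of $\rho$ lie in $[0,s]$. Their sum is $2s$, which gives $|\rho|^2\leq2s^2$ and $0\leq\theta\leq1$.

\subsection{Basic estimates}
The averaging identity behind the first lemma is standard; see for instance \cite[Section 2.2]{LMP26b}.

\begin{lemma}\label{lem inner}
If $A$ and $B$ have nonnegative sectional curvature, then
\[
6\langle A,B\rangle\leq S(A)S(B)+\langle\Ric(A),\Ric(B)\rangle.
\]
\end{lemma}

\begin{proof}
The Jacobi operators $A_v=A(\cdot,v,\cdot,v)$ and $B_v=B(\cdot,v,\cdot,v)$ are positive semidefinite, so
\begin{equation}\label{trace}
\tr(A_vB_v)\leq\tr A_v\,\tr B_v.
\end{equation}
We take expectations, using $\EE\,v_av_bv_cv_d=\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$. The right-hand side of \eqref{trace} gives
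\[
S(A)S(B)+2\langle\Ric(A),\Ric(B)\rangle,
\]
and the left-hand side gives
\[
\langle\Ric(A),\Ric(B)\rangle+4\langle A,B\rangle+\sum A_{iajb}B_{ibja}.
\]
The Bianchi identity says that $A_{iajb}-A_{ibja}=A_{ijab}$, and likewise for $B$. Multiplying these two identities and summing yields
\[
8\langle A,B\rangle-2\sum A_{iajb}B_{ibja}=4\langle A,B\rangle.
\]
Thus $\sum A_{iajb}B_{ibja}=2\langle A,B\rangle$, and the lemma follows.
\end{proof}

The next two estimates depend on $\theta$ in opposite ways.

\begin{lemma}\label{lem moment}
If $E$ satisfies \eqref{cond}, then
\[
\mu\leq\frac{9^5}{2520}\,(1+119\,\theta).
\]
\end{lemma}

\begin{proof}
Let $p_j=\tr\rho^j$. The $j$th cumulant of the random variable $\rho(v,v)$ is $2^{j-1}(j-1)!\,p_j$. Also, $\EE|v|^{10}=6\cdot8\cdot10\cdot12\cdot14=80640$. Therefore
\begin{align*}
80640\,\mu=\EE\,\rho(v,v)^5={}&p_1^5+20p_1^3p_2+60p_1p_2^2+80p_1^2p_3\\
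&+160p_2p_3+240p_1p_4+384p_5.
\end{align*}
We have $p_1\leq2\cdot9$, and $p_j\leq9^{j-2}p_2=2\cdot9^j\theta$ for $j\geq2$. Since $\theta^2\leq\theta$, the sum above is at most
\[
9^5\bigl(32+(320+480+640+640+960+768)\,\theta\bigr)=32\cdot9^5(1+119\,\theta).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop Pf}
If $E$ satisfies \eqref{cond}, then
\[
\Pf(I+E)\leq\frac{104}5-18\,\theta.
\]
\end{proposition}

\begin{proof}
Put $q=\Pf(I,E,E)$. Contracting the definition of $\Pf$ gives the usual expressions
\[
\Pf(I,I,E)=\frac s{15},\qquad q=\frac{S(E)^2-4|\rho|^2+4|E|^2}{360}.
\]
Consequently,
\begin{equation}\label{expand}
\Pf(I+E)=1+\frac s5+3q+\Pf(E).
\end{equation}
Lemma \ref{lem inner} with $A=B=E$ gives $6|E|^2\leq4s^2+|\rho|^2$, and so
\begin{equation}\label{q}
q\leq\frac{2s^2-|\rho|^2}{108}\leq\frac32(1-\theta).
\end{equation}

To estimate the cubic term, let $T$ be the algebraic curvature tensor such that
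\[
\langle A,T\rangle=\Pf(A,E,E)
\]
for all algebraic curvature tensors $A$. Given an orthonormal basis, take $A=(e_1\wedge e_2)\otimes(e_1\wedge e_2)$, and let $W$ be the span of $e_3,\dots,e_6$. The definition of $\Pf$ gives
\[
T_{1212}=\frac{4\cdot2^2\cdot4!}{2^3\cdot6!}\,\Pf(E|_W)=\frac1{15}\Pf(E|_W).
\]
By Milnor's inequality, $T$ has nonnegative sectional curvature. In particular, $\Ric(T)\geq0$ and $S(T)=2\langle I,T\rangle=2q\geq0$. Since the eigenvalues of $\rho$ are at most $s$, Lemma \ref{lem inner} gives
\[
6\Pf(E)=6\langle E,T\rangle\leq2s\cdot2q+s\cdot2q=6sq\leq54q.
\]
Inserting this and \eqref{q} into \eqref{expand}, we obtain
\[
\Pf(I+E)\leq\frac{14}5+12q\leq\frac{14}5+18(1-\theta).\qedhere
\]
\end{proof}

\subsection{Two examples}
On $\CP^3$ with holomorphic sectional curvature $4$, the tensor $E$ has sectional curvature $3\langle Je_1,e_2\rangle^2$ on the plane spanned by orthonormal vectors $e_1,e_2$. Here $s=9$, $\rho=3g$, and $\theta=\frac13$. The Gauss--Bonnet integrand $\Pf(I+E)=\frac{64}5$ is large, while $\mu=243$ is small.

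At the other extreme is $E=9\,(e_1\wedge e_2)\otimes(e_1\wedge e_2)$, for which $\theta=1$. Now $\Pf(I+E)=\frac{14}5$ and $\mu=9^5/21$, so equality holds in both Lemma \ref{lem moment} and Proposition \ref{prop Pf}.

\section{Proof of Theorem \ref{thm loop}}

We begin with an estimate for Jacobi fields that remains valid past conjugate points. Set
\[
c_j=\Bigl(\frac j{5-j}\Bigr)^{5-j},\qquad\text{so that}\qquad c_3=\frac94,\quad c_4=4.
\]

\begin{lemma}\label{lem Jacobi}
Let $0<\ell<\pi$, and let $P(t)$, $0\leq t\leq\ell$, be a continuous family of positive semidefinite symmetric $5\times5$ matrices. Let $J$ be the matrix solution of
\[
J''+(1+P)J=0,\qquad J(0)=0,\quad J'(0)=1.
\]
Suppose that the quadratic form $\int_0^\ell\bigl(|Y'|^2-|Y|^2-\langle PY,Y\rangle\bigr)\,dt$ on $H^1_0([0,\ell],\R^5)$ has index $j\in\{3,4\}$. Then
\[
c_j\,|\det J(\ell)|\leq\frac1{5^5}\left(\int_0^\ell\sin t\,\sin(\ell-t)\tr P(t)\,dt\right)^5.
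\]
\end{lemma}

\begin{proof}
Because $\ell<\pi$, the operator $-\partial_t^2-1$ with Dirichlet conditions has a positive inverse $G$ of trace class. The operator $L=P^{1/2}GP^{1/2}$ on $L^2([0,\ell],\R^5)$ is positive semidefinite and has a continuous kernel. Let $\lambda_1\geq\lambda_2\geq\dots\geq0$ be its eigenvalues. By Mercer's theorem,
\begin{equation}\label{trL}
\tr L=\int_0^\ell\frac{\sin t\,\sin(\ell-t)}{\sin\ell}\tr P(t)\,dt.
\end{equation}
The substitution $Y=G^{1/2}\xi$ turns the quadratic form into $\langle(1-G^{1/2}PG^{1/2})\xi,\xi\rangle$ on $L^2$. The operators $G^{1/2}PG^{1/2}$ and $L$ have the same nonzero eigenvalues, with multiplicity. Hence
\begin{equation}\label{BS}
\lambda_j>1\geq\lambda_{j+1}.
\end{equation}

Next we prove the determinant formula
\begin{equation}\label{GY}
\det J(\ell)=\sin^5\ell\,\prod_i(1-\lambda_i).
\end{equation}
Let $\Phi_z(t,r)$ solve $\partial_t^2\Phi_z+(1+zP(t))\Phi_z=0$ with $\Phi_z=0$ and $\partial_t\Phi_z=1$ at $t=r$. Put $J_z(t)=\Phi_z(t,0)$. For small real $z$, the Dirichlet inverse $G_z$ of $-\partial_t^2-1-zP$ has the kernel
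\[
G_z(t,r)=J_z(t)J_z(\ell)^{-1}\Phi_z(\ell,r)-\mathbf 1_{\{t>r\}}\Phi_z(t,r).
\]
Variation of constants gives $\partial_zJ_z(\ell)=-\int_0^\ell\Phi_z(\ell,r)P(r)J_z(r)\,dr$. Since $P^{1/2}G_zP^{1/2}=L(1-zL)^{-1}$, another application of Mercer's theorem shows that
\[
\frac d{dz}\log\det J_z(\ell)=-\int_0^\ell\tr\bigl(G_z(r,r)P(r)\bigr)\,dr=-\sum_i\frac{\lambda_i}{1-z\lambda_i}.
\]
Thus $\det J_z(\ell)=\sin^5\ell\,\prod_i(1-z\lambda_i)$ for small real $z$. Both sides are entire functions of $z$, and $z=1$ gives \eqref{GY}.

By \eqref{BS}, the factors in \eqref{GY} with $i>j$ lie in $[0,1]$. Consider the $j$ numbers $\lambda_1-1,\dots,\lambda_j-1$ together with $5-j$ copies of $\frac j{5-j}$. These five positive numbers have sum $\lambda_1+\dots+\lambda_j\leq\tr L$. The arithmetic--geometric mean inequality now gives
\[
c_j\,|\det J(\ell)|\leq\sin^5\ell\cdot c_j\prod_{i=1}^j(\lambda_i-1)\leq\Bigl(\frac{\sin\ell\,\tr L}5\Bigr)^5.
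\]
In view of \eqref{trL}, this is the assertion.
\end{proof}

The total weight in Lemma \ref{lem Jacobi} is
\[
h(\ell)=\int_0^\ell\sin t\,\sin(\ell-t)\,dt=\frac{\sin\ell-\ell\cos\ell}2.
\]

\begin{lemma}\label{lem H}
The constant $H=\int_0^\pi h(\ell)^5\,d\ell$ is less than $6.1$.
\end{lemma}

\begin{proof}
The function $f(\ell)=\frac\pi2\sin^3\frac\ell2-h(\ell)$ vanishes at $0$ and at $\pi$, and
\[
f'(\ell)=\sin\tfrac\ell2\,\cos\tfrac\ell2\,\Bigl(\tfrac{3\pi}4\sin\tfrac\ell2-\ell\Bigr).
\]
The last factor is concave, vanishes at $0$ with positive slope, and is negative at $\pi$. So $f$ first increases and then decreases, and $f\geq0$ on $[0,\pi]$. It follows that
\[
H\leq\frac{\pi^5}{32}\int_0^\pi\sin^{15}\tfrac\ell2\,d\ell=\frac{128\,\pi^5}{6435}<6.1.\qedhere
\]
\end{proof}

For the rest of this section, $(M,g)$ and $\beta_j$ are as in Theorem \ref{thm loop}. The tensor $E=R-I$ satisfies \eqref{cond} at each point, so \eqref{defs} defines continuous functions $\theta$ and $\mu$ on $M$. A bar denotes the average of a function over $M$.

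\begin{proposition}\label{prop count}
We have
\[
\Bigl(\frac94\beta_3+4\beta_4\Bigr)\vol(M)\leq\frac{H}{5^5}\,|\Sph^5|\,\bar\mu.
\]
\end{proposition}

\begin{proof}
Let $N_j(x,y)$ be the number of geodesics from $x$ to $y$ with Morse index $j$. For each $x$, Sard's theorem shows that almost every $y$ is not conjugate to $x$ along any geodesic. For such a pair, the space of paths from $x$ to $y$ has the homotopy type of a CW complex with one $j$-cell for each geodesic of index $j$ \cite[Theorem 17.3]{Mil63}. This path space is homotopy equivalent to $\Omega M$, so $N_j(x,y)\geq\beta_j$. Hence
\begin{equation}\label{lower}
(c_3\beta_3+c_4\beta_4)\vol(M)^2\leq\int_M\int_M\bigl(c_3N_3+c_4N_4\bigr)(x,y)\,dy\,dx.
\end{equation}

Let $UM$ be the unit tangent bundle with the Liouville measure, and let $\gamma_u$ be the geodesic with initial velocity $u\in UM$. In a parallel orthonormal frame of $\dot\gamma_u^\perp$, the Jacobi operator is $1+P_u(t)$, where
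\[
P_u(t)\geq0,\qquad\tr P_u(t)=\rho\bigl(\dot\gamma_u(t),\dot\gamma_u(t)\bigr).
\]
Let $J_u$ be the corresponding matrix solution from Lemma \ref{lem Jacobi}. On the unit vectors at $x$, the map $(\ell,u)\mapsto\exp_x(\ell u)$ has Jacobian $|\det J_u(\ell)|$.

If $\ell>\pi$, the index form of $\gamma_u|_{[0,\ell]}$ is negative definite on the fields $\sin(\pi t/\ell)\,e$ with $e$ parallel and normal, so the index is at least $5$. Define $c(\ell,u)=c_j$ if $\gamma_u|_{[0,\ell]}$ has index $j\in\{3,4\}$, and $c(\ell,u)=0$ otherwise. By the area formula, the right-hand side of \eqref{lower} equals
\begin{equation}\label{area}
\int_0^\pi\int_{UM}c(\ell,u)\,|\det J_u(\ell)|\,du\,d\ell.
\end{equation}
For $0<\ell<\pi$, Lemma \ref{lem Jacobi} and Jensen's inequality give
\[
c(\ell,u)\,|\det J_u(\ell)|\leq\frac{h(\ell)^4}{5^5}\int_0^\ell\sin t\,\sin(\ell-t)\,\bigl(\tr P_u(t)\bigr)^5\,dt.
\]
The geodesic flow preserves the Liouville measure. Therefore, for every $t$,
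\[
\int_{UM}\bigl(\tr P_u(t)\bigr)^5\,du=\int_{UM}\rho(u,u)^5\,du=|\Sph^5|\vol(M)\,\bar\mu.
\]
So \eqref{area} is at most $5^{-5}H\,|\Sph^5|\vol(M)\,\bar\mu$. Dividing \eqref{lower} by $\vol(M)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm loop}]
We may assume that $\chi(M)>0$. By \eqref{GB}, the average $\overline{\Pf(R)}$ is then positive, and
\[
\vol(M)\,\overline{\Pf(R)}=\frac8{15}\,\chi(M)\,|\Sph^5|.
\]
Multiplying the inequality of Proposition \ref{prop count} by $\overline{\Pf(R)}$, we obtain
\begin{equation}\label{product}
\chi(M)\,(9\beta_3+16\beta_4)\leq\frac{15\,H}{2\cdot5^5}\;\bar\mu\;\overline{\Pf(R)}.
\end{equation}
The bounds in Lemma \ref{lem moment} and Proposition \ref{prop Pf} are affine in $\theta$, so they pass to averages. Thus
\begin{align*}
\bar\mu\;\overline{\Pf(R)}
&\leq\frac{9^5}{2520}\,(1+119\,\bar\theta)\Bigl(\frac{104}5-18\,\bar\theta\Bigr)\\
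&=\frac{9^5}{2520}\cdot2142\,\Bigl(\frac1{119}+\bar\theta\Bigr)\Bigl(\frac{52}{45}-\bar\theta\Bigr)\\
&\leq\frac{9^5}{2520}\cdot\frac{2142}4\Bigl(\frac1{119}+\frac{52}{45}\Bigr)^2<17100.
\end{align*}
By Lemma \ref{lem H}, the right-hand side of \eqref{product} is less than
\[
\frac{15\cdot6.1\cdot17100}{6250}<251<260.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm main}}

We recall the theorem of Adams and Hilton \cite{AH56}. Let $Z$ be a CW complex with one $0$-cell and no $1$-cells. Then the chains on $\Omega Z$ are chain equivalent to a free associative differential graded ring with one generator of degree $k-1$ for each $k$-cell, $k\geq2$. Up to sign, the differential of a generator is the cellular boundary of its cell plus a sum of products of generators.

\begin{lemma}\label{lem torsion}
Let $M^6$ be a closed, simply connected rational homology sphere that is not an integral homology sphere. Then there is a prime $p$ such that
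\[
\dim H_3(\Omega M;\F_p)\geq4,\qquad\dim H_4(\Omega M;\F_p)\geq6.
\]
\end{lemma}

\begin{proof}
By Poincar\'e duality and the universal coefficient theorem, the integral homology groups satisfy $H_1=H_4=H_5=0$ and $H_3\cong H_2$. So $H_2$ is a nonzero finite group. Write
\[
H_2\cong\Z/m_1\oplus\dots\oplus\Z/m_r,\qquad r\geq1,\quad1<m_1\mid m_2\mid\dots\mid m_r,
\]
and let $p$ be a prime dividing $m_1$.

By \cite[Proposition 4C.1]{Hat02}, $M$ is homotopy equivalent to a CW complex with one generator cell and one relator cell for each finite cyclic summand of its homology. Besides one $0$-cell and one $6$-cell, this complex has $r$ cells of dimension $2$, $2r$ of dimension $3$, and $r$ of dimension $4$. Its cellular boundary maps vanish modulo $p$, since $p$ divides every $m_i$.

Hence $H_*(\Omega M;\F_p)$ is the homology of a tensor algebra $(\mathcal A,d)$ on $V_1\oplus V_2\oplus V_3\oplus V_5$, where $V_i$ has degree $i$ and
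\[
\dim V_1=r,\qquad\dim V_2=2r,\qquad\dim V_3=r,\qquad\dim V_5=1.
\]
The differential of each generator is a sum of products. Denoting tensor products by juxtaposition, we conclude from the degrees that
\[
dV_1=dV_2=0,\qquad dV_3\subset V_1V_1.
\]
In particular, every word in $V_1$ and $V_2$ is a cycle. In degree four, we have $\mathcal A_4=V_1^4\oplus U\oplus Y$, where
\[
U=V_1V_1V_2\oplus V_1V_2V_1\oplus V_2V_1V_1\oplus V_2V_2,\qquad Y=V_1V_3\oplus V_3V_1.
\]

First, $d\mathcal A_4=dY\subset V_1^3$. So the space of cycles $V_1V_2\oplus V_2V_1$ injects into homology, and $\dim H_3(\mathcal A)\geq4r^2\geq4$.

Next, the space of cycles $U\oplus\ker(d|_Y)$ injects into $\mathcal A_4/V_1^4$. We have $\dim U=6r^3+4r^2$, and $\dim\ker(d|_Y)\geq2r^2-r^3$ because $dY\subset V_1^3$. Now consider the boundaries coming from degree five. Words in $V_1$ and $V_2$ contribute nothing. Words with one letter in $V_3$ and two letters in $V_1$ have boundary in $V_1^4$. The remaining words span $V_2V_3\oplus V_3V_2\oplus V_5$, which has dimension $4r^2+1$. So the image of $d\mathcal A_5$ in $\mathcal A_4/V_1^4$ has dimension at most $4r^2+1$. Therefore
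\[
\dim H_4(\mathcal A)\geq(6r^3+4r^2)+(2r^2-r^3)-(4r^2+1)=5r^3+2r^2-1\geq6.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop sphere}
Let $(M^6,g)$ be a closed, simply connected rational homology sphere with $K_{\min}\geq1$ and $S\leq48$. Then $M$ is diffeomorphic to $\Sph^6$.
\end{proposition}

\begin{proof}
We have $\chi(M)=2$. If $M$ were not an integral homology sphere, Lemma \ref{lem torsion} would provide a field $\F_p$ for which
\[
\chi(M)\,(9\beta_3+16\beta_4)\geq2\,(36+96)=264,
\]
contrary to Theorem \ref{thm loop}. So $M$ is a simply connected integral homology sphere, and hence a homotopy sphere. Every homotopy $6$-sphere is diffeomorphic to $\Sph^6$, by the work of Smale \cite{Sma62} and of Kervaire and Milnor \cite{KM63}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Since $S_0\geq K_{\min}$, the hypothesis gives $K_{\min}>\frac58K_{\min}$, and so $K_{\min}>0$. Rescale so that $K_{\min}=1$. Then $S<48$.

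By \cite[Theorem 1.1]{LMP26}, a closed connected $n$-manifold, $n\geq4$, with $\sec>\frac S{n(n+2)}$ at every point has $H^j(M;\R)=0$ for $1\leq j\leq n-1$. Thus $M$ is a rational homology sphere, and Proposition \ref{prop sphere} applies.
\end{proof}

\section{Rigidity}

We use the following case of \cite[Theorem 1.5]{LMP26}. Suppose that a closed, connected, nonflat Riemannian $n$-manifold, $n\geq4$, has $\sec\geq\frac S{n(n+2)}$ at every point. Then either its real cohomology vanishes in degrees $1,\dots,n-1$, or $n$ is even and the manifold is isometric, up to scaling, to a quotient of $\CP^{n/2}$ with the Fubini--Study metric.

\begin{proof}[Proof of Theorem \ref{thm rigidity}]
From $K_{\min}\geq\frac58S_0\geq\frac58K_{\min}$ we get $K_{\min}\geq0$. If $K_{\min}=0$, then $S_0\leq0$ and $g$ is flat, which is excluded. After rescaling, we therefore have $K_{\min}=1$ and $S\leq48$.

By Myers' theorem, the Riemannian universal cover $\widetilde M$ is closed, so the result quoted above applies to it. If $\widetilde M$ is a rational homology sphere, then it is diffeomorphic to $\Sph^6$ by Proposition \ref{prop sphere}. Otherwise $\widetilde M$ is, up to scaling, a simply connected quotient of $\CP^3$, and hence is $\CP^3$ itself.
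\end{proof}

\end{document}
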